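# Toeplitz operators over p-adic fields and ℓ²-approximation in the weight aspect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a subgroup of type $FP_\infty$ of a complex semisimple group. Guerrero Sánchez and Souza conjectured that $\dim H^i(\Gamma,V_\lambda)/\dim V_\lambda$ converges to an $\ell^2$-Betti number of $\Gamma$ as the highest weight $\lambda$ grows, with error $O(1/\min\lambda_j)$. We prove this for every semisimple group. We also prove a power saving that is uniform up to the walls of the Weyl chamber. As a consequence, the number of cohomological cuspidal representations of $GL_N/\mathbb Q$ of fixed level admits a power saving in the weight for every $N\ge3$. For $GL_3$ the bound $k^{3-4/27+\epsilon}$ improves to $k^2$. The method is $p$-adic, and in part resembles the Toeplitz operator technique that Puchol used for coefficient bundles of growing rank.

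## 1. Introduction

Let $G$ be a connected semisimple algebraic group over $\mathbb C$, with centre $Z$. For a dominant weight $\lambda=\sum\lambda_j\omega_j$, let $V_\lambda$ be the irreducible representation of highest weight $\lambda$, and let $\chi_\lambda$ be its central character.

If $\Gamma\subset G$ is of type $FP_\infty$, then trivially $\dim H^i(\Gamma,V_\lambda)=O(\dim V_\lambda)$. For arithmetic $\Gamma$ these dimensions count automorphic forms of fixed level and weight $\lambda$. In the absence of discrete series, it is a well-known problem to improve the trivial bound by a power. The analogous problem in $p$-adic towers of levels was solved by Calegari and Emerton [CE].

Guerrero Sánchez and Souza [GS, Conjectures 1.1 and 1.2] predict that, for every such $\Gamma$, discrete or not,

$$\frac{\dim H^i(\Gamma,V_\lambda)}{\dim V_\lambda}=\beta_i^{\chi_\lambda}(\Gamma)+O\Big(\frac1{\min_j\lambda_j}\Big).\tag{1}$$

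The number $\beta_i^\chi(\Gamma)$ is defined below. It is the $\ell^2$-Betti number $\beta_i^{(2)}(\Gamma)$ when $\Gamma\cap Z=1$.

### Previous results

To my knowledge, the best previous results are the following.

* **$SL_2$ over a number field that is not totally real.** Finis, Grunewald and Tirao [FGT] saved a logarithm in the Bianchi case. Marshall [M1] and Hu [Hu] saved powers. Fu [Fu] obtained the bound $O(\dim V_\lambda/\min\lambda_j)$.
* **Congruence subgroups of $SL_3(\mathbb Z)$.** For $\lambda=k(\omega_1+\omega_2)$, Marshall [M2] proved $\dim H^2(\Gamma,V_\lambda)\ll k^{3-4/27+\epsilon}$. He explains there why his argument does not reach $GL_N$ for $N\ge4$, or $GL_3$ over other fields.
* **General subgroups.** When all simple factors of $G$ have type $A_1$, [GS] proves convergence in (1), and proves the error term for some finite-index subgroup of $\Gamma$.

### New results

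Let $G_s$ be the simple factors of $G$, let $I_s$ index the simple roots of $G_s$, and let $n=\max_s\dim G_s$. Put

$$a(\lambda)=\min\{\lambda_j:\lambda_j\neq0\},\qquad b(\lambda)=\min_s\max_{j\in I_s}\lambda_j,\qquad \varepsilon(\lambda)=\min\big\{a(\lambda)^{-1},\ b(\lambda)^{-1/n}\big\}.\tag{2}$$

Whenever $\varepsilon(\lambda)$ appears we assume $b(\lambda)\ge1$. This means that no simple factor acts trivially on $V_\lambda$.

Let $A$ be a matrix over the abstract group algebra $\mathbb C[G]$. For a finite-dimensional module $V$, let $\operatorname{rk}_VA$ be the rank of the linear map that $A$ induces between powers of $V$, divided by $\dim V$.

For a character $\chi$ of $Z$, define a positive trace on $\mathbb C[G]$ by $\tau_\chi(g)=\chi(g)$ for $g\in Z$, and $\tau_\chi(g)=0$ otherwise. The von Neumann rank $\operatorname{rk}_\chi A$ is the mass of $(0,\infty)$ for the spectral measure of $A^*A$. This is the measure whose moments are $(\operatorname{Tr}\otimes\tau_\chi)((A^*A)^k)$.

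**Theorem A.** *For every matrix $A$ over $\mathbb C[G]$ there is a constant $C$ such that, for all $\lambda$ with $b(\lambda)\ge1$,*
$$|\operatorname{rk}_{V_\lambda}A-\operatorname{rk}_{\chi_\lambda}A|\le C\,\varepsilon(\lambda).$$

Suppose $\Gamma\subset G$ is of type $FP_{i+1}$ over $\mathbb C$. Take a free resolution of the trivial module with finite ranks $r_j$ and boundary matrices $A_j$ for $j\le i+1$, where $A_0=0$. As in [GS], set
$$\beta_i^\chi(\Gamma)=r_i-\operatorname{rk}_\chi A_i-\operatorname{rk}_\chi A_{i+1}.$$

**Theorem B.** *For every subgroup $\Gamma\subset G$ of type $FP_{i+1}$ over $\mathbb C$,*
$$\frac{\dim H^i(\Gamma,V_\lambda)}{\dim V_\lambda}=\beta_i^{\chi_\lambda}(\Gamma)+O(\varepsilon(\lambda)).$$

These theorems prove both conjectures of [GS], and their rank versions in [GS, §2], for all $G$ and without passing to a subgroup of finite index. They also go further, because only one coordinate of $\lambda$ in each simple factor has to grow. Section 7 shows that this condition is necessary, and that the error term is optimal along every ray $\lambda=k\lambda_0$.

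**Corollary C.** *Let $\mathbf G$ be a connected semisimple group over $\mathbb Q$, with symmetric space $X$. Let $\Gamma\subset\mathbf G(\mathbb Q)$ be a torsion-free arithmetic subgroup, with Euler characteristic $e(\Gamma)$. Then*
$$\dim H^i(\Gamma,V_\lambda)=\begin{cases}|e(\Gamma)|\dim V_\lambda+O(\varepsilon(\lambda)\dim V_\lambda)&\text{if }2i=\dim X,\\ O(\varepsilon(\lambda)\dim V_\lambda)&\text{otherwise.}\end{cases}$$

*Suppose moreover that $\mathbf G=\operatorname{Res}_{k/\mathbb Q}\mathbf H$, where $\mathbf H$ is simply connected and absolutely almost simple, and that infinitely many primes are inert in $k$. Then the errors are $O((\dim V_\lambda)^{1-\delta})$ for all dominant $\lambda$. Here $\delta=1/(|\Phi^+|\dim\mathbf G)$, and $\Phi^+$ is the set of positive roots of $\mathbf G_{\mathbb C}$.*

The condition on $k$ holds for $\mathbb Q$, for cyclic fields, and for fields of prime degree.

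**Corollary D.** *Fix $N\ge3$ and a compact open subgroup $K_f\subset GL_N(\mathbb A_f)$. Let $\mathcal A_\lambda$ be the set of cuspidal automorphic representations $\pi$ of $GL_N/\mathbb Q$ that are trivial on $\mathbb R_{>0}$ and satisfy $\pi_f^{K_f}\ne0$ and $H^*(\mathfrak{sl}_N,SO(N);\pi_\infty\otimes V_\lambda)\neq0$. Then for all $\lambda\neq0$,*
$$|\mathcal A_\lambda|\ll\dim V_\lambda\cdot\min\Big\{a(\lambda)^{-1},\ (\max_j\lambda_j)^{-1/(N^2-1)}\Big\}.$$
*In particular, $|\mathcal A_\lambda|\ll k^2$ for $N=3$ and $\lambda=k(\omega_1+\omega_2)$.*

I do not claim that the exponent $1/n$ in (2) is optimal. For a particular arithmetic group the true growth may also be smaller than these bounds. For $GL_3$ it is expected to be of order $k$ [M2].

### The method

Puchol [Pu] studies operators with coefficients in spaces $H^0(Y,L^k)$ whose dimension tends to infinity, so that there is no limiting operator. Building on [BMZ] and [MM], he treats the whole family as one operator with Toeplitz coefficients. He makes every estimate in operator norm, which is insensitive to the dimension, and reads off the asymptotics from the symbol.

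By the Borel–Weil theorem, $V_\lambda$ is such a space of sections. Over $\mathbb C$, two things prevent a direct application of this idea. Group elements move the points of $Y$, so they are not Toeplitz operators. Also, a norm approximation does not distinguish zero eigenvalues from small ones.

We work over a $p$-adic field. There, a subgroup of finite index is so close to the identity that it acts by operators $\sum c_\alpha(x)\partial^\alpha$ that are bounded on a Fock space, uniformly in $\lambda$. These are the analogues of Toeplitz operators on Bargmann space, where $\partial_j$ has symbol $\bar z_j$. Errors of smaller norm vanish exactly on reduction to the residue field. Section 5 shares with [Pu] the use of uniform operator-norm bounds and symbols; we prove the estimates here.

Several other ingredients have precedents.

* The passage to Iwasawa algebras follows [CE], [FL] and [GS].
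* Reducing $V_\lambda$ with respect to a supremum norm appears in [M2].
* For $SL_2$, Fu [Fu] combines a symbol count with a faithfulness theorem for affinoid enveloping algebras; see also [AW].

The main new ingredient is Lemma 3.2. It says that, for a *transcendental* Borel subgroup, sections of controlled degree approximate the indicator functions of cosets. Its proof uses Lagrange interpolation in the manner of Amice [Am].

## 2. The p-adic setting

The following notation is used in Sections 2–6.

Let $p$ be an odd prime, with $|p|=1/p$. Let $F$ be a complete algebraically closed extension of $\mathbb Q_p$ of infinite transcendence degree. Its residue field $\Bbbk$ is infinite. Let $E\subset F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $k_E$.

Let $\mathbf G=\prod_s\mathbf G_s$ be a simply connected semisimple group over $\mathbb Q_p$, decomposed into its $\mathbb Q_p$-almost simple factors. Let $I_s$ index the simple roots of $(\mathbf G_s)_F$, and put $n_s=\dim\mathbf G_s$ and $n=\max n_s$. We define $a$, $b$ and $\varepsilon$ by (2) using these data. For split $\mathbf G$ this agrees with Section 1. The representations $V_\lambda$ are now taken over $F$.

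For a compact $p$-adic Lie group $H$, let $\Lambda(H)=\mathcal O[[H]][1/p]$ be the algebra of bounded $E$-valued measures on $H$. It acts on a finite-dimensional continuous representation $V$ by $\mu v=\int hv\,d\mu(h)$. Put
$$\kappa_V(\mu)=\frac{\dim\ker(\mu|V)}{\dim V}.$$

The central estimate is the following.

**Theorem 2.1.** *Let $U\subset\mathbf G(\mathbb Q_p)$ be an open uniform subgroup, and let $0\ne\mu\in\Lambda(U)$. Then $\kappa_{V_\lambda}(\mu)\le C_\mu\,\varepsilon(\lambda)$.*

The two bounds that make up this theorem are proved in Sections 4 and 5.

### Reduction and counting

Let $\mathcal B$ be either $C(H,F)$ or the space of null sequences in $F$, with the supremum norm. In both cases the supremum is attained. For a subspace $W\subset\mathcal B$, let $\overline W$ be the space of $\Bbbk$-valued functions obtained by reducing the unit ball of $W$. An operator $T$ on $\mathcal B$ with $\|T\|\le1$ induces an operator $\overline T$ on $\overline{\mathcal B}$.

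**Lemma 2.2.** *If $W$ is finite-dimensional, then $\dim_\Bbbk\overline W=\dim_FW$. If also $\|T\|\le1$, then*
$$\dim(W\cap\ker T)\le\dim(\overline W\cap\ker\overline T).$$

*Proof.* We claim that $W$ has a basis $f_1,\dots,f_r$ of vectors of norm one, together with points $y_1,\dots,y_r$, such that $f_j(y_l)=\delta_{jl}$. Choose $f_1$ and $y_1$ with $\|f_1\|=1$ and $f_1(y_1)=1$. Apply induction to $\{f\in W:f(y_1)=0\}$, and then replace $f_1$ by $f_1-\sum_{l\ge2}f_1(y_l)f_l$. This proves the claim.

The unit ball of $W$ is therefore $\bigoplus\mathcal O_Ff_j$, and the $\bar f_j$ form a basis of $\overline W$. The second assertion follows by applying the first to $W\cap\ker T$. ∎

**Lemma 2.3.** *Let $P\neq0$ be a polynomial in $\xi_1,\dots,\xi_d$ over a field, of degree at most $M$, and let $D_j\ge1$. The quotient of the polynomial ring by $(P,\xi_1^{D_1},\dots,\xi_d^{D_d})$ has dimension at most $M\prod_jD_j/\min_jD_j$.*

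*Proof.* Let $\xi^\alpha$ be the leading monomial of $P$ for some monomial order. The quotient is spanned by the monomials $\xi^\eta$ such that $\eta_j<D_j$ for all $j$ and $\eta_j<\alpha_j$ for some $j$. There are at most $\sum_j\alpha_j\prod_{l\ne j}D_l$ of these. ∎

### Iwasawa algebras

We use the following standard facts [DDMS, Chapters 4, 7 and 9]. Let $H$ be a uniform pro-$p$ group with minimal generating set $h_1,\dots,h_d$.

* The subgroup $H_m=H^{p^m}$ is normal of index $p^{md}$.
* The graded ring of $k_E[[H]]$ for the augmentation filtration is $\operatorname{Sym}(k_E\otimes H/H^p)=k_E[\xi_1,\dots,\xi_d]$, where $\xi_j$ is the symbol of $h_j-1$.
* Consequently $k_E[[H]]$ and $\Lambda(H)$ are left and right Noetherian domains. In particular they are Ore domains.

Call $\mu\in\mathcal O[[H]]$ *primitive* if its reduction $\bar\mu\in k_E[[H]]$ is nonzero. Equivalently, $|\mu(c)|=1$ for some coset $c$ of some $H_m$. Every nonzero $\mu\in\Lambda(H)$ can be written uniquely as $\varpi^r\mu_0$ with $\mu_0$ primitive. Let $\sigma(\mu)\in k_E[\xi]\setminus\{0\}$ be the symbol of $\bar\mu_0$. The map $\sigma$ is multiplicative.

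The next estimate goes back to Harris [Ha].

**Lemma 2.4.** *If $\mu$ is primitive, then the kernel of $\bar\mu$ on $\Bbbk[H/H_m]$ has dimension at most $\deg\sigma(\mu)\,p^{-m}[H:H_m]$. The same bound holds for the kernel of $\mu$ on $F[H/H_m]$.*

*Proof.* For the first assertion we may work over $k_E$ and bound the cokernel. The cokernel is the quotient of $k_E[[H]]$ by a right ideal that contains $\bar\mu$ and the elements $h_j^{p^m}-1=(h_j-1)^{p^m}$. Its associated graded module is therefore a quotient of $k_E[\xi]/(\sigma(\mu),\xi_1^{p^m},\dots,\xi_d^{p^m})$. Now apply Lemma 2.3. The second assertion follows because reduction cannot increase rank. ∎

**Lemma 2.5.** *Let $H$ be an open uniform subgroup of the uniform group $U$, and let $0\neq\mu\in\Lambda(U)$. Then $\Lambda(U)\mu$ contains a primitive element of $\mathcal O[[H]]$.*

*Proof.* Right multiplication by $\mu$ is an injective endomorphism of $\Lambda(U)$, which is a free left $\Lambda(H)$-module of finite rank. It becomes bijective after tensoring with the skew field of fractions of $\Lambda(H)$. So its cokernel is a torsion module, and the class of $1$ is killed by a nonzero element of $\Lambda(H)$. Rescale that element to make it primitive. ∎

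Replacing $\mu$ by a left multiple can only enlarge its kernel. So in proving Theorem 2.1 we may assume that $\mu$ is a primitive measure on any open uniform subgroup $H\subset U$ that we have fixed in advance.

## 3. Sections that approximate indicator functions

Choose a Borel subgroup $\mathbf B_0$ of $\mathbf G$ over $\overline{\mathbb Q}_p$. Choose $y\in\mathbf G(F)$ that lies on no proper closed subvariety defined over $\overline{\mathbb Q}_p$. This is possible because $F$ has infinite transcendence degree.

Put $\mathbf B^-=y^{-1}\mathbf B_0y$. Choose a maximal torus in $\mathbf B^-$, and call the roots of $\mathbf B^-$ negative. By the Borel–Weil theorem,
$$V_\lambda=\{f\in F[\mathbf G]:\ f(bg)=\lambda(b)f(g)\ \text{ for all }b\in\mathbf B^-\},\qquad(hf)(g)=f(gh).$$

Products of elements of $V_\lambda$ and $V_\nu$ lie in $V_{\lambda+\nu}$. They span it, because it is irreducible. Let $\Delta_i\in V_{\omega_i}$ be the highest weight vector with $\Delta_i(1)=1$. Let $\mathfrak g_s$ be the Lie algebra of $\mathbf G_s$ over $\mathbb Q_p$.

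**Lemma 3.1.** *For each $i\in I_s$ there is $f\in V_{\omega_i}$ with $f(1)=0$ such that the $\mathbb Q_p$-linear map $df|_1:\mathfrak g_s\to F$ is injective.*

*Proof.* The elements of $V_{\omega_i}$ are the matrix coefficients $g\mapsto v^*(gv)$, where $v^*$ spans the $\mathbf B^-$-stable line of the dual representation. The stabilizer of this line is a maximal parabolic subgroup. Its Lie algebra is $\mathfrak p=\operatorname{Ad}(y)^{-1}\mathfrak p_0$, with $\mathfrak p_0$ defined over $\overline{\mathbb Q}_p$. Let $f_1,\dots,f_r$ be a basis of $\{f\in V_{\omega_i}:f(1)=0\}$. The common kernel of the differentials $df_j|_1$ is $\mathfrak p$.

We claim that $\mathfrak g_s\cap\mathfrak p=0$. Suppose that $X\in\mathfrak g_s$ and $\operatorname{Ad}(y)X\in\mathfrak p_0$. By the choice of $y$, we have $\operatorname{Ad}(g)X\in\mathfrak p_0$ for every $g$. So the ideal of $\operatorname{Lie}\mathbf G_F$ generated by $X$ lies in $\mathfrak p_0$.

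Let $\mathfrak s$ be the simple ideal of $\operatorname{Lie}\mathbf G_F$ to which the root $i$ belongs. Since $\mathfrak s\not\subset\mathfrak p_0$, the component of $X$ in $\mathfrak s$ is zero. But the projection $\mathfrak g_s\to\mathfrak s$ is a nonzero homomorphism from a simple $\mathbb Q_p$-Lie algebra, so it is injective. Hence $X=0$, proving the claim.

The values of the $df_j|_1$ on $\mathfrak g_s$ lie in a finitely generated extension $F_0$ of $\mathbb Q_p$. Choose $z\in F$ transcendental over $F_0$, and take $f=\sum_jz^jf_j$. ∎

**Lemma 3.2.** *Fix one index $i_s\in I_s$ for each $s$, and put*
$$\nu_m=\sum_s(p^{mn_s}-1)\,\omega_{i_s}.$$
*Every neighbourhood of $1$ in $\mathbf G(\mathbb Q_p)$ contains an open uniform subgroup $H$ with the following property. For every $m\ge0$ and every coset $c$ of $H_m$ in $H$, there is $\psi_c\in V_{\nu_m}$ such that*
$$\sup_{g\in H}|\psi_c(g)-1_c(g)|<1.$$

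*Proof.* By taking products of subgroups and of functions, it suffices to treat a single factor $\mathbf G_s$. Write $i=i_s$. Take $f$ from Lemma 3.1, and put
$$\varphi=f/\Delta_i,\qquad \ell=d\varphi|_1=df|_1.$$
Then $\|X\|=|\ell(X)|$ is a norm on $\mathfrak g_s$. For a large integer $t$, the set $H=\exp\{X:\|X\|\le p^{-t}\}$ is an open uniform subgroup, and $H_m=\exp\{X:\|X\|\le p^{-t-m}\}$. We take $t$ so large that $|\Delta_i-1|<1$ on $H$.

Near the origin, $\varphi(e^Xe^Y)-\varphi(e^Y)-\ell(X)$ is a convergent power series in $(X,Y)$. Each of its monomials involves $X$ and has total degree at least two. Its absolute value is therefore at most $C\|X\|\max(\|X\|,\|Y\|)$. After increasing $t$, we obtain
$$d(g,h):=|\varphi(g)-\varphi(h)|=\|\log(gh^{-1})\|\qquad(g,h\in H).$$
Thus $d$ is a right-invariant ultrametric on $H$, and the cosets of $H_m$ are its closed balls of radius $p^{-t-m}$.

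Choose a representative $g_c$ of each of the $p^{mn_s}$ cosets, and form the Lagrange polynomial
$$L_c(g)=\prod_{c'\ne c}\frac{\varphi(g)-\varphi(g_{c'})}{\varphi(g_c)-\varphi(g_{c'})}.$$
If $g\in c$, each factor differs from $1$ by an element of absolute value $d(g,g_c)/d(g_c,g_{c'})<1$. So $|L_c(g)-1|<1$.

To treat $g\notin c$, put $\Pi(g)=\prod_{c'\not\ni g}d(g,g_{c'})$. By the ultrametric inequality, $\Pi(g)$ does not depend on the choice of representatives. Right translations are isometries, permute the cosets, and act transitively on $H$. Hence $\Pi$ is constant. If $g$ lies in a coset $c''\neq c$, it follows that
$$|L_c(g)|=\frac{d(g,g_{c''})}{d(g,g_c)}\cdot\frac{\Pi(g)}{\Pi(g_c)}=\frac{d(g,g_{c''})}{d(g,g_c)}<1.$$

Finally, put $\psi_c=\Delta_i^{p^{mn_s}-1}L_c$. This is a homogeneous polynomial of degree $p^{mn_s}-1$ in $f$ and $\Delta_i$, so it lies in $V_{\nu_m}$. It satisfies $|\psi_c-1_c|<1$ everywhere on the compact set $H$. ∎

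## 4. The uniform bound

**Proposition 4.1.** *In the situation of Theorem 2.1, $\kappa_{V_\lambda}(\mu)\le C\,b(\lambda)^{-1/n}$.*

*Proof.* For each $s$, let $i_s\in I_s$ be an index at which $\lambda_i$ is largest. There are finitely many possible tuples $(i_s)$, so we may fix one. Take $H\subset U$ from Lemma 3.2. By Lemma 2.5, assume that $\mu$ is a primitive measure on $H$.

Since $H$ is Zariski dense in $\mathbf G$, restriction embeds every $V_\nu$ in $C(H,F)$. The measure $\mu$ acts on $C(H,F)$ through right translations, with operator norm at most one. On the reduction, which is the space of locally constant $\Bbbk$-valued functions, it acts through $\bar\mu$.

Let $m\ge0$ be the largest integer with $p^{mn}\le b(\lambda)$. Put
$$\mathcal E=\bigoplus_{c\in H/H_m}1_c\cdot\overline{V_\lambda}.$$
By Lemma 3.2, each $1_c$ lies in $\overline{V_{\nu_m}}$. Therefore
$$\overline{V_\lambda}\subset\mathcal E\subset\overline{V_{\lambda+\nu_m}}.\tag{3}$$

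The group $H$ permutes the summands of $\mathcal E$ transitively. So $\mathcal E$ is induced from a finite-dimensional smooth representation of $H_m$. Since $H_m$ is pro-$p$ and $\Bbbk$ has characteristic $p$, that representation has a filtration with trivial one-dimensional quotients. Hence $\mathcal E$ has an $H$-stable filtration with quotients $\Bbbk[H/H_m]$.

Kernel dimensions are subadditive in filtrations. Lemmas 2.2 and 2.4, together with (3), now give
$$\dim\ker(\mu|V_\lambda)\le\dim\ker(\bar\mu|\mathcal E)\le\deg\sigma(\mu)\,p^{-m}\dim V_{\lambda+\nu_m}.$$

Each coordinate of $\nu_m$ is at most the corresponding coordinate of $\lambda$. Weyl's dimension formula therefore gives $\dim V_{\lambda+\nu_m}\le2^{|\Phi^+|}\dim V_\lambda$. Since $p^{-m}<p\,b(\lambda)^{-1/n}$, the proposition follows. ∎

*Remark.* The inclusion (3) is a Toeplitz product formula. The proof of Lemma 2.2 gives a projection $P:C(H,F)\to V_\lambda$ of norm one. The Toeplitz operators $T_v=PvP$ then satisfy $\|T_v\|\le\|v\|$. If $v$ and $w$ are $\mathcal O_F$-valued functions on $H/H_m$, then by (3) the reduction of $T_vT_w-T_{vw}$ has rank at most $\dim V_{\lambda+\nu_m}-\dim V_\lambda$. For fixed $m$ this is $O(\dim V_\lambda/b(\lambda))$. It plays the role of the relation $T_vT_w=T_{vw}+O(1/k)$ in [Pu].

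## 5. The sharp bound

**Proposition 5.1.** *In the situation of Theorem 2.1, $\kappa_{V_\lambda}(\mu)\le C/a(\lambda)$.*

*Proof.* Let $I=\{i:\lambda_i\ne0\}$. This set meets every $I_s$. For a positive root $\gamma$, let $w(\gamma)$ be the largest $\lambda_i$ with $i$ in the support of $\gamma$. List the positive roots whose support meets $I$ as $\gamma_1,\dots,\gamma_d$, in such a way that
$$a(\lambda)\le w(\gamma_1)\le\dots\le w(\gamma_d).$$
There are finitely many possibilities for $I$ and for this ordering, so we fix both. All constants below are independent of $\lambda$ subject to these choices.

**Step 1: $V_\lambda$ lies in a box of polynomials of comparable dimension.**

Let $\mathbf P\supset\mathbf B^-$ be the parabolic subgroup whose Levi factor has the simple roots outside $I$. If $\nu$ is a dominant weight supported in $I$, then $f(hg)=\nu(h)f(g)$ for all $f\in V_\nu$ and $h\in\mathbf P$.

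Let $u_\gamma$ parametrize the root subgroup of $\gamma$, and put
$$u(x)=u_{\gamma_1}(x_1)\cdots u_{\gamma_d}(x_d).$$
By the Bruhat decomposition, the map $(h,x)\mapsto hu(x)$ identifies $\mathbf P\times\mathbb A^d$ with the open set $\{\prod_{i\in I}\Delta_i\ne0\}$ of $\mathbf G_F$. So $f\mapsto f(u(x))$ embeds $V_\lambda$ in $F[x]$.

Suppose that $\lambda_i>w(\gamma_j)$. Then $i$ is not in the support of any of $\gamma_1,\dots,\gamma_j$. Every $f\in V_{\omega_i}$ is left invariant under these root subgroups, so $f(u(x))$ does not depend on $x_j$.

The space $V_\lambda$ is spanned by products that have $\lambda_i$ factors from $V_{\omega_i}$ for each $i$. Hence there are constants $C_0$ and $C_1$, with $C_1$ a positive integer, such that every $f\in V_\lambda$ satisfies
$$\deg_{x_j}f(u(x))\le C_0\sum_{i:\ \lambda_i\le w(\gamma_j)}\lambda_i<D_j:=C_1w(\gamma_j).$$
Thus $V_\lambda$ is contained in
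$$W=\{f\in F[x]:\deg_{x_j}f<D_j\text{ for all }j\}.$$
Since $\langle\lambda,\gamma_j^\vee\rangle\ge w(\gamma_j)$, Weyl's dimension formula gives
$$\prod_jD_j\le C_2\dim V_\lambda,\qquad\text{and also}\qquad\min_jD_j\ge a(\lambda).\tag{4}$$

**Step 2: $\mu$ acts as a differential operator with uniformly decaying coefficients.**

Write $u(x)g\in\mathbf P\,u(\phi(x,g))$. Put $J_i(x,g)=\Delta_i(u(x)g)$ and $J^\lambda=\prod_{i\in I}J_i^{\lambda_i}$. On $V_\lambda\subset F[x]$ the group then acts by
$$(gf)(x)=J^\lambda(x,g)\,f(\phi(x,g)).$$

Each $J_i$ is a regular function of $(x,g)$, and $J_i(x,1)=1$. Each $\phi_j$ is a regular function divided by a power of $\prod_{i\in I}J_i$, and $\phi(x,1)=x$.

Let $F\langle x\rangle$ be the Tate algebra with its Gauss norm. For $g$ near $1$, the functions $J_i(\cdot,g)$ and $\phi_j(\cdot,g)$ therefore lie in $F\langle x\rangle$, depend continuously on $g$, and satisfy
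$$\|J_i(\cdot,g)-1\|<1,\qquad\|\phi_j(\cdot,g)-x_j\|\le p^{-2}.\tag{5}$$

Choose $i_s\in I\cap I_s$ for each $s$. Take $H\subset U$ from Lemma 3.2, so small that (5) holds on $H$. By Lemma 2.5, assume that $\mu$ is a primitive measure on $H$. For any polynomial $f$, define
$$T_\lambda f=\int_HJ^\lambda(x,g)f(\phi(x,g))\,d\mu(g)\in F\langle x\rangle.$$
On $V_\lambda$ this is the action of $\mu$. By Taylor's formula,
$$T_\lambda=\sum_\alpha c_\alpha(x)\,\partial^\alpha,\qquad c_\alpha=\frac1{\alpha!}\int_HJ^\lambda(x,g)\,(\phi(x,g)-x)^\alpha\,d\mu(g).$$
Since $v_p(\alpha!)\le|\alpha|$, the estimates (5) give
$$\|c_\alpha\|\le p^{-|\alpha|}\quad\text{for every }\lambda.\tag{6}$$

**Step 3: the operator is uniformly bounded away from zero.**

Choose a coset $c$ of some $H_m$ with $|\mu(c)|=1$. Let $q(x)=\psi_c(u(x))$, with $\psi_c$ as in Lemma 3.2. This polynomial does not depend on $\lambda$.

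For $g\in H$ we have $\psi_c(g)=J^{\nu_m}(0,g)\,q(\phi(0,g))$. By (5), both $J^{\nu_m}(0,g)$ and $J^\lambda(0,g)$ reduce to $1$. So the function $g\mapsto J^\lambda(0,g)\,q(\phi(0,g))$ differs from $1_c$ by less than one in supremum norm. Integrating against $\mu$, we get
$$\Big|\sum_\alpha c_\alpha(0)\,\partial^\alpha q(0)\Big|=|(T_\lambda q)(0)|=1.$$
Choose an integer $M$ such that $|\partial^\alpha q(0)|\le p^M$ for all $\alpha$. Then
$$\max_\alpha\|c_\alpha\|\ge p^{-M}\quad\text{for every }\lambda.\tag{7}$$

Multiply $T_\lambda$ by a scalar so that $\max_\alpha\|c_\alpha\|=1$. This does not change its kernel. By (6) and (7), the reductions $\bar c_\alpha\in\Bbbk[x]$ vanish for $|\alpha|>M$.

Let $r\le M$ be the largest $|\alpha|$ with $\bar c_\alpha\neq0$. Since $\Bbbk$ is infinite, there is a point $x_0\in\mathcal O_F^d$ at which the principal symbol
$$\varsigma(\xi)=\sum_{|\alpha|=r}\bar c_\alpha(\bar x_0)\,\xi^\alpha$$
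is a nonzero polynomial. The point $x_0$ and the polynomial $\varsigma$ may depend on $\lambda$, but $M$ does not.

**Step 4: the principal symbol bounds the kernel.**

Put $z=x-x_0$. This translation preserves $W$, the Tate algebra and the Gauss norm. Consider the Fock space
$$\mathcal F=\Big\{\sum_\eta a_\eta\frac{z^\eta}{\eta!}\ :\ a_\eta\to0\Big\},\qquad\text{with norm }\max_\eta|a_\eta|.$$
The operators $z_j$ and $\partial_j$ have norm at most one on $\mathcal F$. Hence $T_\lambda$ extends to an operator on $\mathcal F$ of norm at most one, with reduction $\overline T_\lambda=\sum_{|\alpha|\le r}\bar c_\alpha\partial^\alpha$.

The space $\overline{\mathcal F}$ is graded, with basis the classes $z^{[\eta]}$ of $z^\eta/\eta!$. The operator $z_j$ has degree $1$, and $\partial_j$ has degree $-1$. Thus $\overline T_\lambda$ is the sum of $\varsigma(\partial)$, which has degree $-r$, and terms of higher degree.

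The subspace $\overline W$ is graded, with basis the $z^{[\eta]}$ such that $\eta_j<D_j$ for all $j$. If an element of $\overline W$ is killed by $\overline T_\lambda$, then its lowest homogeneous component is killed by $\varsigma(\partial)$. Together with Lemma 2.2, this gives
$$\dim\ker(\mu|V_\lambda)\le\dim(\overline W\cap\ker\overline T_\lambda)\le\dim(\overline W\cap\ker\varsigma(\partial)).$$

Finally, $\overline W$ is dual to $\Bbbk[\xi]/(\xi_1^{D_1},\dots,\xi_d^{D_d})$, with $z^{[\eta]}$ dual to $\xi^\eta$. Under this duality $\partial_j$ is the transpose of multiplication by $\xi_j$. By Lemma 2.3 and (4), the last dimension is at most
$$\frac{M\prod_jD_j}{\min_jD_j}\le\frac{MC_2}{a(\lambda)}\dim V_\lambda.\qquad∎$$

Propositions 4.1 and 5.1 prove Theorem 2.1.

## 6. Matrices and identification of the limit

Assume now that $\mathbf G$ is the generic fibre of a semisimple group scheme $\mathcal G$ over $\mathbb Z_p$, and that $p$ does not divide the order of its centre. Let $K=\mathcal G(\mathbb Z_p)$, and let $Z$ be the group of $\mathbb Z_p$-points of the centre.

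The group $U=\ker(K\to\mathcal G(\mathbb F_p))$ is uniform, and $U/U^p$ is $\operatorname{Lie}\mathcal G_{\mathbb F_p}$ with the adjoint action of $K$. The kernel of the adjoint representation is the centre, which is finite étale over $\mathbb Z_p$. Hence $Z\cap U=1$, and the finite group
$$\Omega=K/(Z\times U)$$
acts faithfully on $U/U^p$.

Assume that $E$ contains the $|Z|$-th roots of unity. For a character $\chi$ of $Z$, put
$$\mathbf e_\chi=|Z|^{-1}\sum_{z\in Z}\chi(z)^{-1}z,\qquad R=\mathbf e_\chi\Lambda(K),\qquad S=\Lambda(U).$$
Then $R=\bigoplus_{\omega\in\Omega}S\tilde\omega$ is a crossed product, where the $\tilde\omega$ are coset representatives and $\tilde1=1$.

Let $\mathcal D$ be the skew field of fractions of $S$. The crossed product extends to an Artinian ring $Q=\bigoplus_\omega\mathcal D\tilde\omega$. Any finite subset of $Q$ has a common left denominator, and a common right denominator, in $S\setminus\{0\}$.

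**Lemma 6.1.** *The ring $Q$ is simple.* (Compare [AB].)

*Proof.* The multiplicative map $\sigma$ extends to a homomorphism from $\mathcal D^\times$ to the abelian group $k_E(\xi)^\times$. So $\sigma$ is invariant under inner automorphisms of $\mathcal D$. For $h\in U\setminus U^p$, the symbol $\sigma(h-1)$ is the class of $h$ in $U/U^p$. Since $\Omega$ acts faithfully on $U/U^p$, conjugation by $\tilde\omega$ is not an inner automorphism of $\mathcal D$ when $\omega\ne1$.

In a nonzero ideal of $Q$, take a nonzero element $x$ with as few terms as possible. After multiplying by a unit, we may assume that $x=1+\sum_{\omega\ne1}d_\omega\tilde\omega$. For every $d\in\mathcal D$, the element $dx-xd$ of the ideal has fewer terms, so it is zero. Thus
$$d\,d_\omega=d_\omega\,(\tilde\omega d\tilde\omega^{-1})\qquad\text{for all }d\in\mathcal D.$$
If some $d_\omega$ were nonzero, conjugation by $\tilde\omega$ would be inner. Hence $x=1$. ∎

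**Lemma 6.2.** *For each matrix $A$ over $R$ there are a number $\rho(A)$, nonzero elements $\mu_1,\dots,\mu_4\in S$ and a constant $C$ such that every nonzero finite-dimensional representation $V$ of $R$ over $F$ satisfies*
$$|\operatorname{rk}_VA-\rho(A)|\le C\sum_{j=1}^4\kappa_V(\mu_j).$$

*Proof.* By Lemma 6.1, $Q\cong M_t(\mathcal D')$ for a skew field $\mathcal D'$. Let $r$ be the rank of $A$ as a matrix over $\mathcal D'$, and put $\rho(A)=r/t$.

Let $A'$ be the block diagonal sum of $t$ copies of $A$. Over $\mathcal D'$ it has rank $tr$, as does the identity matrix $I_r\in M_r(Q)$. Hence there are matrices $X_1,Y_1,X_2,Y_2$ over $Q$ such that
$$X_1A'Y_1=I_r,\qquad A'=X_2Y_2,$$
and $X_2$ has $r$ columns. Choose nonzero $\mu_j\in S$ such that $\mu_1X_1$, $Y_1\mu_2$, $\mu_3X_2$ and $Y_2\mu_4$ have entries in $R$.

The identity $(\mu_1X_1)A'(Y_1\mu_2)=\mu_1\mu_2I_r$ gives
$$t\operatorname{rk}_VA\ge r\,\big(1-\kappa_V(\mu_1)-\kappa_V(\mu_2)\big).$$
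The identity $\mu_3A'\mu_4=(\mu_3X_2)(Y_2\mu_4)$ gives $\operatorname{rk}_V(\mu_3A'\mu_4)\le r$. If $A'$ has size $l\times l'$, it follows that
$$t\operatorname{rk}_VA\le r+l\,\kappa_V(\mu_3)+l'\kappa_V(\mu_4).\qquad∎$$

To identify $\rho(A)$ we use Lück's approximation theorem, in the form for complex coefficients due to Jaikin-Zapirain [JZ]:

> Let $\Gamma$ be a finitely generated group, and let $\Gamma_m$ be a decreasing chain of normal subgroups of finite index with trivial intersection. For every matrix $B$ over $\mathbb C[\Gamma]$, the ranks $\operatorname{rk}_{\mathbb C[\Gamma/\Gamma_m]}B$ converge to the von Neumann rank $\operatorname{rk}_\Gamma B$.

**Theorem 6.3.** *Let $L\subset\mathbb C$ be a field that contains the $|Z|$-th roots of unity, and fix an embedding $L\subset E$. Let $A$ be a matrix over the abstract group algebra $L[K]$. Define $\operatorname{rk}_\chi A$ as in Section 1, using the pair $Z\subset K$. Then*
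$$|\operatorname{rk}_{V_\lambda}A-\operatorname{rk}_{\chi_\lambda}A|\le C\,\varepsilon(\lambda).$$

*Proof.* Since $Z$ has finitely many characters, we may fix $\chi=\chi_\lambda$. By Lemma 6.2 and Theorem 2.1,
$$\operatorname{rk}_{V_\lambda}A=\rho(\mathbf e_\chi A)+O(\varepsilon(\lambda)).$$

Next consider $W_m=\mathbf e_\chi F[K/U_m]$, where $U_m=U^{p^m}$. This $R$-module is free over $F[U/U_m]$. By Lemmas 2.4 and 6.2, $\operatorname{rk}_{W_m}A$ tends to $\rho(\mathbf e_\chi A)$.

Let $\Gamma\subset K$ be generated by $Z$ and by the group elements that occur in $A$. Put $\Gamma_m=\Gamma\cap U_m$. As a $\Gamma$-module, $F[K/U_m]$ is a sum of copies of $F[\Gamma/\Gamma_m]$. The ranks on these modules can be computed over $L$. Therefore
$$\operatorname{rk}_{W_m}A=|Z|\operatorname{rk}_{\mathbb C[\Gamma/\Gamma_m]}(\mathbf e_\chi A)\longrightarrow|Z|\operatorname{rk}_\Gamma(\mathbf e_\chi A).$$

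Let $\tau_\Gamma$ be the standard trace on $\mathbb C[\Gamma]$. The element $\mathbf e_\chi$ is a central self-adjoint idempotent, and $\tau_\chi(x)=|Z|\,\tau_\Gamma(\mathbf e_\chi x)$. So the last limit equals $\operatorname{rk}_\chi A$. Hence $\rho(\mathbf e_\chi A)=\operatorname{rk}_\chi A$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Lift $A$ to the simply connected cover of $G$. This does not change $\operatorname{rk}_{V_\lambda}A$. It does not change $\operatorname{rk}_{\chi_\lambda}A$ either, because $\tau_{\chi_\lambda}$ pulls back to the corresponding trace on the cover. So we may assume that $G=\mathcal G(\mathbb C)$ for a simply connected Chevalley group scheme $\mathcal G$.

Choose a finitely generated subring $R_0\subset\mathbb C$ that contains the coefficients of $A$ and the $|Z|$-th roots of unity. Enlarge it so that $\mathcal G(R_0)$ contains $Z$ and all group elements occurring in $A$. Let $L$ be its field of fractions.

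Cassels' embedding theorem [Ca] states that a finitely generated field of characteristic zero embeds in $\mathbb Q_p$ for infinitely many $p$, in such a way that a prescribed finite set of nonzero elements maps to units. So there are a prime $p\nmid2|Z|$ and an embedding $L\subset\mathbb Q_p$ with $R_0\subset\mathbb Z_p$.

Each $V_\lambda$ is defined over $\mathbb Q$. Hence $\operatorname{rk}_{V_\lambda}A$ is the same over $\mathbb C$, over $L$ and over $F$. Since $\mathcal G$ is split, the two definitions of $\varepsilon$ agree. Theorem 6.3 now gives the result. ∎

**Proof of Theorem B.** Apply $\operatorname{Hom}_\Gamma(-,V_\lambda)$ to the free resolution. This gives
$$\frac{\dim H^i(\Gamma,V_\lambda)}{\dim V_\lambda}=r_i-\operatorname{rk}_{V_\lambda}A_i-\operatorname{rk}_{V_\lambda}A_{i+1}.$$
Now apply Theorem A to $A_i$ and $A_{i+1}$. ∎

**Proof of Corollary C.** By Borel and Serre [BS], $\Gamma$ has a finite classifying space. Since it is torsion-free, it meets the centre trivially.

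The $\ell^2$-Betti numbers of $\Gamma$ vanish unless $2i=\dim X$, and in that degree the $\ell^2$-Betti number is $|e(\Gamma)|$. All of them vanish if $\mathbf G(\mathbb R)$ has no compact Cartan subgroup. For cocompact lattices this is [Bo2]; see also [Lü, Chapter 5]. The general case follows from Gaboriau's proportionality theorem [Ga]. Theorem B now gives the first assertion.

For the second assertion, choose an inert prime $p$ so large that $\mathbf G$ has a model $\mathcal G$ as in Section 6 and $\Gamma\subset\mathcal G(\mathbb Z_p)$. The group $\mathbf G_{\mathbb Q_p}$ is $\mathbb Q_p$-almost simple. So in Theorem 6.3 we have $b(\lambda)=\max_j\lambda_j$ and $n=\dim\mathbf G$.

The boundary matrices may be taken over $\mathbb Z[\Gamma]$. The $V_\lambda$ are defined over $\overline{\mathbb Q}$, which we embed in $F$. Theorem 6.3, with $L$ a cyclotomic field, bounds the error by $O(b(\lambda)^{-1/n}\dim V_\lambda)$ for $\lambda\neq0$. Weyl's formula gives $\dim V_\lambda\le(b(\lambda)+1)^{|\Phi^+|}$, and the assertion follows. ∎

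**Proof of Corollary D.** We argue as in [M2, §1.1]. After shrinking $K_f$, the space $GL_N(\mathbb Q)\backslash GL_N(\mathbb A)/\mathbb R_{>0}K_f$ is a finite disjoint union of quotients $\Gamma_j\backslash SL_N(\mathbb R)$, with $\Gamma_j$ torsion-free and arithmetic. Cuspidal cohomology injects into ordinary cohomology [Bo1]. Hence
$$|\mathcal A_\lambda|\le\sum_{i,j}\dim H^i(\Gamma_j,V_\lambda).$$
For $N\ge3$ the group $SL_N(\mathbb R)$ has no compact Cartan subgroup, so $e(\Gamma_j)=0$. Corollary C gives the stated bound. For $N=3$ and $\lambda=k(\omega_1+\omega_2)$ we have $\dim V_\lambda=(k+1)^3$ and $a(\lambda)=k$. ∎

**Sharpness.** Let $g_s\neq1$ lie in a root subgroup of $G_s$, and let $\Gamma_s=\langle g_s\rangle\cong\mathbb Z$. Restrict $V_\lambda$ to the corresponding $SL_2$. The weights that occur are at most $C\max_{j\in I_s}\lambda_j$. So every Jordan block of $g_s$ has size at most $1+C\max_{j\in I_s}\lambda_j$. Therefore
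$$\frac{\dim H^0(\Gamma_s,V_\lambda)}{\dim V_\lambda}\ge\frac1{1+C\max_{j\in I_s}\lambda_j},\qquad\text{whereas }\ \beta_0^{(2)}(\Gamma_s)=0.$$

It follows that the error in Theorem B tends to zero for all $\Gamma$ if and only if $b(\lambda)\to\infty$. It also follows that the rate $1/a(\lambda)$ cannot be improved in general when $a(\lambda)$ and $b(\lambda)$ are comparable. This is the case along every ray $k\lambda_0$ with $b(\lambda_0)\ge1$.
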